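\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\B}{\mathbb B}
\newcommand{\F}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GF}{GF}

\begin{document}
\title{Large deviations and gradient flows for Brownian hard disks in the plane}
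\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $n$ mutually reflecting Brownian disks of diameter $n^{-1/2}$ in the plane, subject to an on-site and a mean-field potential. We prove that their empirical measure converges to the solution of a nonlinear diffusion equation driven by the equilibrium hard-disk pressure. The density need not be small, and phase transitions are allowed. We also prove a large-deviation upper bound on path space, and the matching lower bound at every locally positive path that is driven by a bounded gradient force. The rate function is the energy-dissipation functional of the free energy in the Wasserstein metric.

Gavish, Nyquist and Peletier obtained this structure for hard rods on the line and expected it to fail in higher dimensions. In the plane it persists. The main step is to show, with randomly chosen solutions of a Monge--Amp\`ere equation, that the collisional stress cannot concentrate on force chains.
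\end{abstract}
\maketitle

\section{Introduction}

\subsection{Continuum modelling of particles of finite size}
A suspension of colloids or ions can be described particle by particle, or through a density. If the particles fill a positive fraction of space, the second description has to say how their size affects the free energy that drives the motion and the dissipation that resists it. The limit equation alone does not separate these two ingredients, but the large deviations of the particle system do \cite{ADPZ,MPR}.

Gavish, Nyquist and Peletier \cite{GNP} determined both ingredients for Brownian hard rods on the line. The size of the rods changes the free energy, while the dissipation remains that of the Wasserstein metric. Their proof maps the rods to point particles, which is possible only in one dimension. They expected a different metric in higher dimensions, where spheres have to move around one another. In this paper we treat hard disks in the plane, and find the Wasserstein metric again.

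\subsection{Sterically interacting particles}
In one dimension the continuum limit is due to Rost \cite{Rost} for hard rods and to Varadhan \cite{Var} for soft repulsive potentials. In higher dimensions one expects $\partial_t\rho=\frac12\Delta P(\rho)$, with $P$ the equilibrium pressure, and a mobility proportional to $\rho$; see Spohn \cite{Spohn} and the non-rigorous derivation in \cite{Saha}. For hard spheres, Bruna and Chapman \cite{BC} computed the first correction in the volume fraction by matched asymptotics.

The closest rigorous results concern pair potentials without a hard core. Butt\`a and Lebowitz \cite{BL} obtain the limit as long as the equation has a smooth solution in the one-phase region. Uchiyama \cite{Uch} allows phase transitions, under an unproved hypothesis that limits the concentration of particles. The recent theorems on hypersingular interactions \cite{MS} and on extended particles on a lattice \cite{BBGW} are one-dimensional. We know of no earlier proof of the continuum limit for Brownian hard spheres in dimension $d\ge2$, at any fixed positive volume fraction.

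\subsection{The model: hard disks in the plane}
The state space is
\[
\Omega_n:=\{y\in(\R^2)^n:\ |y_i-y_j|>n^{-1/2}\text{ for }i\ne j\}.
\]
Any other constant in front of $n^{-1/2}$ can be removed by rescaling. The centres solve
\begin{equation}\label{sde}
dY_i=-\nabla V(Y_i)\,dt-\frac1n\sum_j\nabla W(Y_i-Y_j)\,dt+dB_i,
\end{equation}
with normal reflection at $\partial\Omega_n$. This equation is well posed \cite{ST}. The domain is Lipschitz, because dilations are transversal to all constraints, and the solution is the diffusion of the Neumann Dirichlet form \cite{Chen}. We write $\pi_n:=\frac1n\sum_i\delta_{y_i}$, and give $\cP(\R^2)$ the narrow topology with the bounded-Lipschitz metric $d_{BL}$.

\begin{assumption}
The functions $V,W$ are $C^2$, with bounded first and second derivatives, and $V(y)\ge c_1|y|-c_2$ with $c_1>0$. The function $W$ is even and bounded, and $D^2W$ is integrable.
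\end{assumption}

Let $Z_m(\Lambda)$ be the volume of $\{x\in\Lambda^m:|x_i-x_j|>1\text{ for }i\neq j\}$, and let $r_*=2/\sqrt3$ be the close-packing density. For $0\le r<r_*$ the free energy density and the pressure are
\[
\varphi(r):=-\lim_{\substack{\Lambda\uparrow\R^2\\ m/|\Lambda|\to r}}\frac1{|\Lambda|}\log\frac{Z_m(\Lambda)}{m!},\qquad P(r):=r\varphi'(r)-\varphi(r).
\]
We put $\varphi(r_*):=\varphi(r_*-)$, $\varphi:=\infty$ beyond $r_*$, and $P:=\infty$ on $[r_*,\infty)$. The pressure may be constant on intervals; this is what a first-order phase transition produces. Set
\[
\cS(\rho):=\frac12\int\varphi(\rho)+\int V\rho,\qquad \F(\rho):=\cS(\rho)+\frac12\int(W*\rho)\rho ,
\]
with value $\infty$ if $\rho$ has no density.

\subsection{Gradient flows}
We define the slope of $\F$ as the norm of its Wasserstein gradient:
\begin{equation}\label{slope}
|\partial\F|^2(\rho):=\int|w_\rho|^2\rho,\qquad \rho\,w_\rho=\tfrac12\nabla P(\rho)+\rho\nabla(V+W*\rho).
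\end{equation}
The slope is $\infty$ unless $P(\rho)\in L^1_{loc}$ and such a $w_\rho\in L^2(\rho)$ exists. For a curve $\rho\in C([0,T];\cP(\R^2))$ we let
\[
\int_0^T|\dot\rho|^2:=\inf\Bigl\{\int_0^T\!\!\int|v|^2\rho:\ \partial_t\rho+\dv(\rho v)=0\Bigr\}.
\]
For curves with finite second moments this is the squared metric speed in the Wasserstein distance \cite[Th.~8.3.1]{AGS}. If $\F(\rho_0)<\infty$, put
\[
\GF(\rho):=\F(\rho_T)-\F(\rho_0)+\frac12\int_0^T|\dot\rho|^2+\frac12\int_0^T|\partial\F|^2(\rho_t)\,dt .
\]

\begin{definition}
A curve $\rho$ is a \emph{solution with force $b$} if $\F(\rho_0)$, $\int_0^T|\partial\F|^2(\rho_t)\,dt$ and $\iint|b|^2\rho$ are finite and, in the sense of distributions,
\begin{equation}\label{pde}
\partial_t\rho=\tfrac12\Delta P(\rho)+\dv\bigl[\rho\,(\nabla V+\nabla W*\rho-b)\bigr].
\end{equation}
It is \emph{regular} if $b=\nabla H$ is a bounded gradient and $\rho$ is bounded away from zero on compact subsets of $(0,T)\times\R^2$.
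\end{definition}

For example, a positive continuous curve with $\F(\rho_0)<\infty$ is regular if $\sup\rho<r_*$, $\nabla\log\rho$ is bounded, and it has a bounded gradient velocity field. Such a curve may pass through any phase transition.

\subsection{Main result I: The force on the disks}
The first theorem involves no dynamics. It says that a bound on the Fisher information identifies the mean force as the gradient of the equilibrium pressure.

\begin{theorem}\label{th:force}
Along some sequence $n\to\infty$, let $f_n$ be probability densities on $\Omega_n$ with $\sqrt{f_n}\in H^1(\Omega_n)$ and $\int|\nabla f_n|^2/f_n\le C_0n$. Suppose that $\pi_n\to\rho$ in probability under $f_n$, with $\rho\in\cP(\R^2)$ deterministic. Then $P(\rho)\in L^1_{loc}$, and for all $u\in C_c^\infty(\R^2;\R^2)$,
\[
\frac1n\int_{\Omega_n}\sum_iu(y_i)\cdot\nabla_if_n\,dy\ \longrightarrow\ -\int P(\rho)\dv u .
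\]
\end{theorem}

\subsection{Main result II: Large deviations of the stochastic evolutions}
As in \cite{GNP}, the initial data are drawn from a tilted equilibrium measure. Let $\cG:\cP(\R^2)\to\R$ be bounded and continuous, and let
\[
\Pb_n^\cG(dy)\propto\exp\Bigl[-n\cG(\pi_n)-2\sum_iV(y_i)\Bigr]\one_{\Omega_n}dy,\qquad I_0:=2\cS+\cG-\inf(2\cS+\cG).
\]
Set $I(\rho):=I_0(\rho_0)+\GF(\rho)$, with $I(\rho):=\infty$ if $I_0(\rho_0)=\infty$.

\begin{theorem}\label{th:ldp}
Start \eqref{sde} from $\Pb_n^\cG$, and consider $\pi_n(\cdot)$ in $C([0,T];\cP(\R^2))$.
\begin{enumerate}
\item $I$ is a good rate function, and $I(\rho)=I_0(\rho_0)+\frac12\min\iint|b|^2\rho$, the minimum being over all $b$ such that $\rho$ is a solution with force $b$.
\item For every closed set $\mathcal C$, $\ \limsup_n\frac1n\log\Pb(\pi_n\in\mathcal C)\le-\inf_{\mathcal C}I$.
\item For every open set $\mathcal O$, $\ \liminf_n\frac1n\log\Pb(\pi_n\in\mathcal O)\ge-\inf\{I(\rho):\rho\in\mathcal O\text{ regular}\}$.
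\end{enumerate}
\end{theorem}

\subsection{Consequences: the limit equation as a Wasserstein gradient flow}
The zeros of $\GF$ are the solutions with force $0$, and they describe the typical behaviour.

\begin{corollary}\label{cor:hydro}
Let $\F(\rho^\circ)<\infty$. There is exactly one solution $\rho$ with force $0$ and $\rho_0=\rho^\circ$. Suppose that $\pi_n(0)\to\rho^\circ$ in probability, and that the initial laws have densities at most $e^{nI_0(\rho^\circ)+o(n)}$ with respect to $\Pb_n^\cG$. Then $\pi_n\to\rho$ in probability in $C([0,T];\cP(\R^2))$. If the initial law is $\Pb_n^\cG$ and $\rho^\circ$ is the only zero of $I_0$, the convergence is almost sure.
\end{corollary}

Such initial laws exist for every $\rho^\circ$ of finite free energy: condition $\Pb^\cG_n$ on slowly shrinking balls around $\rho^\circ$.

\subsection{Ingredients of the proofs}
Theorem~\ref{th:force} follows the one-block and two-block scheme of \cite{GPV,Var}. The hard core creates two obstacles. The contact forces are not controlled by any energy, so a sparse network of chains could carry a macroscopic stress. Moreover, jammed configurations can keep a finite box from equilibrating.

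Two observations remove the first obstacle. A chain that carries a force $F$ buckles unless it is supported sideways by a force of order $\sqrt F$, so the stress tensor has determinant at least of order $F^{3/2}$ there. On the other hand, the determinant of a positive tensor in mechanical equilibrium is integrable. This is Serre's compensated integrability \cite{Serre}, which he proves by testing with a solution of a Monge--Amp\`ere equation. In our setting the chains sit at unknown, random positions. We therefore mark them at random, at a rate chosen so that the dependence of the marks on the configuration is paid for by the contact forces themselves.

The resulting estimate also removes the second obstacle. It provides enough slack to push all disks away from a given ball, by a gap-dependent deformation similar to Richthammer's \cite{Rich}. We then identify the stress by a law of large numbers for the virial, in the spirit of \cite{Uch}. For the two-block estimate we test with the inverse divergence of the density, as in \cite{Var,Lions}.

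The passage from Theorem~\ref{th:force} to the upper bound is inspired by \cite{SS,Fathi}, and is carried out with Davies' exponential weights \cite{Dav}. For the lower bound we steer the disks with a strong Coulomb feedback, and estimate the error with a modulated energy as in \cite{Serfaty}.

\subsection{Conclusion and discussion}
At every regular path the exponential rate is exactly $I$. This rate has the same form as for hard rods, so for a single species of disks the expectation of \cite{GNP} does not hold. Exclusion in the plane changes the free energy and leaves the dissipation untouched.

We do not prove the lower bound at irregular paths, so Theorem~\ref{th:ldp} falls short of a full large-deviation principle. That would follow from a deterministic statement, namely that each path with $I<\infty$ is a limit of regular paths along which $I$ converges. We also do not treat $d\ge3$. The exponents in Proposition~\ref{p:chains} and Lemma~\ref{l:gibbs} depend on the dimension being two.

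\subsection{Overview of the paper and notation}
Section~\ref{s:fun} collects properties of the functionals. Sections~\ref{s:contact}--\ref{s:force} prove Theorem~\ref{th:force}; the central estimate is in Section~\ref{s:chains}. Section~\ref{s:upper} contains the upper bound, and Section~\ref{s:final} completes the proofs.

We write $\langle g,\rho\rangle=\int g\,d\rho$ and $A(\nu)=\nu\cdot A\nu$, and $N=-\frac1{2\pi}\log|\cdot|$. We fix a smooth radial probability density $\eta$, supported in $B(0,4)$ and positive on $\overline{B}(0,3)$, and put $\eta_\ell=\ell^{-2}\eta(\cdot/\ell)$. The centred square of side $\ell$ is $\Lambda_\ell$.

\section{The functionals of this paper}\label{s:fun}

We use the following classical facts \cite[Ch.~3]{Ruelle}, \cite{Gin}. The limit defining $\varphi$ exists along dilates of any parallelogram, is independent of the parallelogram, and is locally uniform on $[0,r_*)$. The function $\varphi$ is convex, and $C^1$ on $(0,r_*)$. Ginibre's inequality $Z_{m+1}/Z_m\ge Z_m/Z_{m-1}-\pi$ makes $P$ Lipschitz on compact subsets of $[0,r_*)$.

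The ratio $Z_{m+1}/Z_m$ is the mean area available to one more centre. It lies between $|\Lambda|-\pi m$ and $\min\{|\Lambda|,\pi(m_{\max}-m)\}$, where $m_{\max}$ is the largest possible number of centres. Hence $1-\pi r\le re^{-\varphi'(r)}\le\min\{1,\pi(r_*-r)\}$. It follows that
\begin{equation}\label{Pfacts}
P\text{ is nondecreasing},\qquad P(r)=r+O(r^2)\text{ as }r\to0,\qquad P(r_*-)=\infty .
\end{equation}

\begin{lemma}\label{l:static}
The images under $\pi_n$ of the measures $e^{-2\sum V(y_i)}\one_{\Omega_n}dy$ are exponentially tight and satisfy the large-deviation bounds with the good rate function $2\cS+1$.
\end{lemma}

\begin{proof}
We recall the standard argument. Exponential tightness follows by comparison with independent particles. Goodness follows from convexity and $\varphi(r)\ge r\log r-r$.

Tile a large square by small squares $Q$. Prescribe $m_Q\approx n\rho(Q)$ centres in $Q$ and $m_0$ centres outside the tiling. Dropping the constraints between different squares, and all constraints outside, bounds the mass of this event by
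\[
\frac{n!}{n^n}\,\frac{(n\int_{\rm out}e^{-2V})^{m_0}}{m_0!}\prod_Qe^{-2m_Q\inf_QV}\frac{Z_{m_Q}(\sqrt n\,Q)}{m_Q!}.
\]
As the tiling grows and is refined, the exponential rate of this expression becomes at most $-2\cS(\rho)-1$.

Conversely, keep the centres at distance $n^{-1/2}$ from the edges. This gives the same rate as a lower bound when $\rho$ is a compactly supported step function with values below $r_*$. Any $\rho$ with $\cS(\rho)<\infty$ is a limit of these, with convergence of $\cS$: truncate, dilate slightly and average over squares.
\end{proof}

By Varadhan's lemma, $\pi_n$ satisfies a large-deviation principle under $\Pb_n^\cG$ with rate function $I_0$.

For the lower bound we need \emph{perturbed} potentials $V+\tilde V_t$ and $W+\tilde W$, with $\tilde V\in C_c^\infty([0,T]\times\R^2)$ and even $\tilde W\in C_c^\infty(\R^2)$. We then write
\[
\cU_t(\rho):=\langle V+\tilde V_t+\tfrac12(W+\tilde W)*\rho,\rho\rangle,\qquad \F_t(\rho):=\tfrac12\textstyle\int\varphi(\rho)+\cU_t(\rho).
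\]
In $\GF$ we use $\F_t$ and add the term $-\int_0^T(\partial_t\cU_t)(\rho_t)\,dt$.

\begin{lemma}\label{l:chain}
Let $\F(\rho_0)<\infty$. Also for perturbed potentials, $\GF(\rho)=\frac12\min\iint|b|^2\rho$ over the $b$ such that $\rho$ is a solution with force $b$. Every solution has $P(\rho)\in L^2(0,T;H^1(\R^2))$. The functional $I$ is a good rate function.
\end{lemma}

\begin{proof}
We may assume that the speed and slope integrals are finite, since otherwise both sides are infinite. Then $\rho\le r_*$, and the first moments of $\rho_t$ are bounded. By \eqref{slope}, $\nabla P(\rho)$ belongs to $L^2(0,T;L^1\cap L^2)$. The level sets $\{P(\rho_t)>c\}$, $c>0$, have finite measure, so Sobolev's inequality gives $P(\rho)\in L^2(0,T;H^1)$.

Let $v\in L^2(\rho)$ be a velocity field for $\rho$. Define $\varphi_k$ by $\varphi_k(0)=0$ and $\varphi_k'=k+\max\{-k,\min\{\varphi',k\}\}$. Since $dP=r\,d\varphi'$, the function $\varphi_k'$ is a Lipschitz function of $P$ that vanishes at $P=0$. Thus $\varphi_k'(\rho)\in L^2(0,T;H^1)$, with gradient $\one_{|\varphi'(\rho)|<k}\nabla P(\rho)/\rho$.

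We use \cite[Lemme~3.3]{Brezis}: a convex lower semicontinuous functional on a Hilbert space is absolutely continuous, and obeys the chain rule, along an $H^1$ curve that has a square-integrable selection of subgradients. Apply it to $\int\varphi_k(\rho)$ on $\{0\le\rho\le r_*,\ \int\rho\le1\}\subset H^{-1}(\R^2)$, and let $k\to\infty$. This gives $\int\varphi(\rho_T)-\int\varphi(\rho_0)=\iint v\cdot\nabla P(\rho)$. Adding the potential terms, we obtain
\[
\GF(\rho)=\tfrac12\min_v\iint|v+w_\rho|^2\rho .
\]
This is the first claim, with $b=v+w_\rho$.

Each of $I_0(\rho_0)-\F(\rho_0)$, $\F(\rho_T)$ and $\int|\dot\rho|^2$ is lower semicontinuous and bounded below. So is the slope. Indeed, if $\rho^k\to\rho$ with bounded slopes, then $P(\rho^k)$ is compact in $L^2_{loc}$, and its limit is $P(\rho)$ by monotonicity. One can then pass to the limit in the dual formula
\begin{equation}\label{dual}
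|\partial\F|^2(\rho)=\sup_{u\in C_c^\infty}\Bigl\{-\int P(\rho)\dv u+\int\bigl(2u\cdot\nabla(V+W*\rho)-|u|^2\bigr)\rho\Bigr\}.
\end{equation}
Finally, sublevel sets of $I$ are equicontinuous and have bounded first moments, so they are compact.
\end{proof}

\section{Contact forces}\label{s:contact}

In Sections~\ref{s:contact}--\ref{s:force} we work under the hypotheses of Theorem~\ref{th:force}, in the microscopic variables $x_i=Ly_i$ with $L=\sqrt n$. The disks now have diameter one. By density we may assume that $f=f_n$ is the square of the restriction of a function in $C_c^\infty(\R^{2n})$. With $\E$ the expectation under $f$ and $\vartheta_i:=|\nabla_{x_i}\log f|$, the hypothesis reads
\begin{equation}\label{fisher}
\E\sum_i\vartheta_i^2\le C_0 .
\end{equation}
Fix $R\geq 2$ and let $\B:=B(0,RL)$. Constants in $\lesssim$ may depend on $C_0$ and $R$, and we enlarge $R$ without comment.

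Put $g_{ij}:=|x_i-x_j|-1$ and $\nu_{ij}:=(x_i-x_j)/|x_i-x_j|$. Let $g_i$ be the smallest of the gaps $g_{ij}$, $j\neq i$. Let $d_i$ be the second smallest, truncated at $1$.

Given the other centres, $x_i$ ranges over the \emph{free region}, which is the complement of the unit balls around them. The \emph{contact measure} $\sigma_i$ is $f$ times arc length on the boundary of this region, times Lebesgue measure in the other centres. At a contact with disk $j$ the inward normal is $\nu=\nu_{ij}$. For a Lipschitz field $\xi$, depending on all centres, the divergence theorem gives
\begin{equation}\label{ibp1}
\E[\dv_i\xi]+\int\xi\cdot\nu\,d\sigma_i=-\E[\xi\cdot\nabla_i\log f].
\end{equation}
The measures $\sigma_i$ and $\sigma_j$ agree on $\{g_{ij}=0\}$. Hence for $X=(X_1,\dots,X_n)$, with $j$ denoting the disk that touches $i$,
\begin{equation}\label{ibp}
\E[\dv X]+\frac12\sum_i\int(X_i-X_j)\cdot\nu\,d\sigma_i=-\E[X\cdot\nabla\log f].
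\end{equation}

\begin{lemma}\label{l:basic}
For Lipschitz $h\ge0$ and $\delta\le1$,
\begin{align}
\delta^{-1}\E[h\one_{g_i<\delta}]&\lesssim\int h\,d\sigma_i+\E[h+|\nabla_ih|+h\vartheta_i],\label{shell}\\
\int h\,d\sigma_i&\lesssim\E[h/d_i+|\nabla_ih|+h\vartheta_i].\label{trace}
\end{align}
Moreover,
\begin{equation}\label{L1}
\sum_i\sigma_i(x_i\in\B)\lesssim L^2,\qquad \E\,\#\{x_i\in\B:g_i<\delta\}\lesssim\delta L^2 .
\end{equation}
\end{lemma}

\begin{proof}
For \eqref{shell}, use \eqref{ibp1} with $\xi=h\sum_j\nu_{ij}(1-g_{ij}/\delta)_+$. For \eqref{trace}, use $\xi=h\nu_{ij}(1-g_i/d_i)_+$, where $j$ is the nearest disk. This field is bounded, and locally Lipschitz away from the finitely many corners of the free region, which can be excised.

Next take $X_i=\nabla\Phi(x_i)$ in \eqref{ibp}, with $\Phi(x)=L\sqrt{L^2+|x|^2}$. All terms on the left are nonnegative, $D^2\Phi\gtrsim\Id$ on $2\B$, and the right-hand side is at most $L\sqrt{nC_0}$. This proves the first bound in \eqref{L1}. The second follows from it and \eqref{shell}.
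\end{proof}

\section{Absence of force chains}\label{s:chains}

By \eqref{trace}, large contact forces require two small gaps at the same disk. The following estimate shows that such disks carry little stress. Throughout, $\beta:=1/20$.

\begin{proposition}\label{p:chains}
For $\delta\le1$, $\displaystyle\ \E\sum_{x_i\in\B}d_i^{-1}\one_{d_i<\delta}\lesssim\delta^\beta L^2+L$.
\end{proposition}

\subsection{Chords}
Let $\kappa>0$ be a small absolute constant and $s_0:=\kappa/10$. Fix a unit vector $e$ and a point $z$. The \emph{window} $B(z,\frac14)$ contains at most one centre; if there is one, we call it $x_i$. Let $D(y)$ be the distance from $y$ to the set
\[
\bigl(\R^2\setminus B(z,\tfrac14)\bigr)\cup\{x_k\pm e^\perp:k\ne i\}.
\]
The points $x_k\pm e^\perp$ are those where $e$ is tangent to a circle. Put $\chi:=\min\{1,(D(x_i)/\kappa-1)_+\}$, and $\chi:=0$ if the window is empty. We say that $x_i$ is in the \emph{core} if $D(x_i)\ge3\kappa$. The \emph{chord} is the maximal segment through $x_i$, parallel to $e$, in the free region. Its length is $s$.

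\begin{lemma}\label{l:cover}
There are finitely many directions $e$ and translates of $20\mathbb Z^2$ with the following property. Whenever $d_i$ is small enough, $x_i$ is in the core and $s\lesssim d_i$ for one of these directions and some $z$ in one of these lattices.
\end{lemma}

\begin{proof}
The disks $l$ with $g_{il}<1/10$ have directions $\nu_{il}$ at least $50^\circ$ apart. Let $j,k$ be the two nearest. The $e$ with $\nu_{ij}\cdot e>0>\nu_{ik}\cdot e$ form an arc of at least $50^\circ$. The $e$ with $|\nu_{il}\cdot e|<10\kappa$ for some such $l$ form boundedly many arcs of length $O(\kappa)$. So a $\kappa$-net of directions contains an $e$ in the first set and outside the second. For this $e$, all tangent points are at distance at least $10\kappa$ from $x_i$, and the line through $x_i$ meets the circles $j$ and $k$ within distance $O(d_i)$, on opposite sides. It remains to choose $z$ with $|z-x_i|\le1/8$.
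\end{proof}

From now on $e$ and the lattice are fixed, and $z$ runs over the lattice points in $\B$.

If $\chi>0$ and $s<s_0$, the ends $y_\pm$ of the chord are at distance at least $\kappa/2$ from the tangent points. Their normals therefore satisfy $|\nu_\pm\cdot e|\gtrsim1$, and $\min\{s,s_0\}$ is locally Lipschitz on $\{\chi>0\}$. Let $\partial_U$ be the derivative when every centre moves with a smooth velocity field $U$. For $y$ on the circle around $x_k$, put $c^U(y):=\nu\cdot(U(y)-U(x_k))$. Differentiating the equations $|y_\pm-x_k|=1$ gives
\begin{equation}\label{ds}
\partial_Us=\sum_\pm\frac{c^U(y_\pm)}{|\nu_\pm\cdot e|}+O\Bigl(s\sup_{B(z,2)}|\nabla U|\Bigr).
\end{equation}

On a chord, $s^{-1}\int h\le h(y_\pm)+\int|\partial_eh|$. Two lines parallel to $e$ at distance $dt$ cut out an arc of length $dt/|\nu\cdot e|$. Let $h\ge0$ be Lipschitz and vanish where $\chi$ does. Let $0\le c\le\bar c$, where $c$ depends on the boundary point and the other centres, and $\bar c$ only on the other centres. Applying the one-dimensional inequality to $hf$ and integrating, we obtain
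\begin{equation}\label{chord}
\E\Bigl[\one_{s<s_0}\frac hs\sum_\pm\frac{c(y_\pm)}{|\nu_\pm\cdot e|}\Bigr]\le\int hc\,d\sigma_i+C\,\E\bigl[\bar c\,(|\partial_eh|+h\vartheta_i)\bigr].
\end{equation}
The constant $1$ in front of the contact term is essential below. With $h=\chi$ and $c=1$, the bound \eqref{L1} and Lemma~\ref{l:cover} yield
\begin{equation}\label{1overs}
\sum_z\E\bigl[\chi s^{-1}\one_{s<s_0}\bigr]\lesssim L^2,\qquad \E\sum_{x_i\in\B}d_i^{-1}\lesssim L^2 .
\end{equation}

\subsection{Convex test functions}
For a set $M$ of lattice points in $\B$, let $\Phi_M$ be the convex Alexandrov solution of
\[
\det D^2\Phi=\sum_{z\in M}\one_{B(z,1)}\ \text{ in }3\B,\qquad \Phi=0\ \text{ on }\partial(3\B).
\]
Besides its existence we use the comparison principle \cite[Ch.~2]{Fig}: if two convex functions on a bounded open set have ordered Monge--Amp\`ere measures, and the one with the larger measure is smaller on the boundary, then it is smaller inside. Outside $2\B$ we replace $\Phi_M$ by the supremum of its supporting planes at points of $2\B$. Put
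\[
U_M:=\eta*\nabla\Phi_M,\qquad a_z(M):=\Delta\Phi_M(B(z,10)).
\]

\begin{lemma}\label{l:MA}
\leavevmode
\begin{enumerate}
\item $\nabla U_M\ge0$ everywhere, and $|\nabla U_M|\lesssim a_z(M)$ on $B(z,2)$. Moreover $|U_M|+a_z(M)\lesssim|M|^{1/2}$ and $\sum_za_z(M)\lesssim L|M|^{1/2}$.
\item If $z\in M$, there is a symmetric matrix $A_z(M)>0$ with $\det A_z(M)\ge1$ such that $\nabla U_M\gtrsim A_z(M)$ on $B(z,2)$.
\item $|U_{M\cup\{z\}}-U_{M\setminus\{z\}}|\lesssim a_z(M\cup\{z\})+a_z(M\setminus\{z\})$ on $B(z,2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The subgradients of the solution cover a disk of radius $|\min\Phi_M|/(6RL)$, and they fill an area $\pi|M|$. So $|\Phi_M|\lesssim L|M|^{1/2}$ on $3\B$, and $|\nabla\Phi_M|\lesssim|M|^{1/2}$ on $2\B$, hence everywhere. The other bounds follow from convexity and the divergence theorem.

(2) Let $A_z$ be the integral over $B(z,1)$ of the absolutely continuous part of $D^2\Phi_M$. That part has determinant $1$ almost everywhere on $B(z,1)$, and $\det^{1/2}$ is concave and homogeneous. So $\det A_z\ge1$. The lower bound on $\nabla U_M$ holds because $\eta>0$ on $\overline B(0,3)$.

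(3) By comparison, $\Phi_{M\setminus\{z\}}-\Phi_{M\cup\{z\}}\ge0$ in $3\B$. By comparison outside $\overline B(z,1)$, this difference attains its maximum in $\overline B(z,1)$. At the maximum point the two functions have a common subgradient. Finally, the subgradients of a convex function $\Phi$ oscillate on $B(z,6)$ by at most $C\Delta\Phi(B(z,10))$. This follows from Poincar\'e's inequality and the interior Lipschitz bound for convex functions.
\end{proof}

\subsection{Random marks}
Fix $\lambda\in(0,s_0/2)$ and $\gamma:=9/10$. Given the configuration, put each $z$ in $M$ independently with probability
\[
p_z:=\frac12\Bigl(\frac\lambda{s_0}\Bigr)^{\gamma}\Bigl(\frac{\tilde s}{s_0}\Bigr)^{-\gamma\chi},\qquad \tilde s:=\min\{s_0,\max\{s,\lambda\}\}.
\]
Then $p_z\le\frac12$, with equality if $\chi=1$ and $s\le\lambda$. The function $p_z$ is Lipschitz and depends only on the centres in $B(z,2)$. In particular the law of $M\setminus\{z\}$ does not depend on the position of $x_i$ in the window at $z$. From now on, expectations and contact integrals include an average over the marks. Since $(\tilde s/s_0)^{-\gamma\chi}\le1+\chi s_0/\tilde s$, the bound \eqref{1overs} gives
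\begin{equation}\label{EM}
\E|M|\lesssim\lambda^\gamma L^2 .
\end{equation}

\begin{lemma}\label{l:master}
With $A:=A_z(M\cup\{z\})$,
\[
\sum_z\E\Bigl[\one_{\chi=1,\,s<\lambda}\,\frac{A(\nu_+)+A(\nu_-)}s\Bigr]+\sum_z\int\one_{\chi=1,\,s<\lambda}\,A(\nu)\,d\sigma_i\lesssim\lambda^{2/5}L^2 .
\]
\end{lemma}

\begin{proof}
For given $z$, let the superscripts $1$ and $0$ refer to $M\cup\{z\}$ and $M\setminus\{z\}$. We thus have fields $U^1,U^0$, masses $a^1,a^0$, and nonnegative functions $c^1=c^{U^1}$, $c^0=c^{U^0}$. Define
\[
\mathcal C:=\sum_z\int\chi p_zc^1\,d\sigma_i,\qquad
\mathcal T:=\sum_z\E\Bigl[\one_{s<s_0}\frac{\chi p_z}s\sum_\pm\frac{c^1(y_\pm)}{|\nu_\pm\cdot e|}\Bigr],
\]
and $\mathcal R:=\log(1/\lambda)\,L\,(\E|M|)^{1/2}$. By Lemma~\ref{l:MA}(1), \eqref{fisher} and $p_z\le1-p_z$,
\begin{equation}\label{errors}
\begin{gathered}
\sum_z\E[p_z(a^0+a^1)]\le\E\sum_za_z(M)\lesssim L(\E|M|)^{1/2},\\
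\sum_z\E[p_za^1\vartheta_i]\lesssim\Bigl(\E\sum_za_z(M)^2\Bigr)^{1/2}\lesssim(L\,\E|M|)^{1/2}.
\end{gathered}
\end{equation}
Along a chord $s$ is constant, so $|\partial_e(\chi p_z)|\lesssim\log(1/\lambda)p_z$. Apply \eqref{chord} with $h=\chi p_z$, $c=c^1$ and $\bar c=Ca^1$. By \eqref{errors},
\begin{equation}\label{TC}
\mathcal T\le\mathcal C+C\mathcal R .
\end{equation}

Now let $X_j$ be the average of $U_M(x_j)$ over the marks, for a given configuration, and insert $X$ in \eqref{ibp}. The right-hand side is $O(\mathcal R)$ by \eqref{fisher} and Lemma~\ref{l:MA}(1). Every contact contributes a nonnegative amount, because $U_M$ is monotone. A contact involves at most one disk in a window. Keeping only the contacts of such disks, and only the event $z\in M$, we see that the contact term is at least $\mathcal C$.

The divergence of $X$ has two parts. One is the average of $\sum_j\dv U_M(x_j)$, which is nonnegative. The other comes from the dependence of the $p_z$ on the configuration, and is the average of $\sum_z\partial_{U^1-U^0}\,p_z$. We have
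\[
\partial\log p_z=-\gamma\chi\one_{\lambda<s<s_0}\frac{\partial s}s-\gamma\log(\tilde s/s_0)\,\partial\chi .
\]
By Lemma~\ref{l:MA}(3), $|\partial_{U^1-U^0}\chi|\lesssim a^0+a^1$. In \eqref{ds} the terms with $c^0$ contribute with a favourable sign, and we drop them. Using \eqref{errors} again, we get $\E[\dv X]\ge-\gamma\mathcal T-C\mathcal R$. Hence
\[
\mathcal C-\gamma\mathcal T\lesssim\mathcal R .
\]
Since $\gamma<1$, this and \eqref{TC} give $\mathcal C+\mathcal T\lesssim\mathcal R$. By \eqref{EM}, $\mathcal R\lesssim\lambda^{2/5}L^2$. By Lemma~\ref{l:MA}(2), $c^1\gtrsim A(\nu)$. The lemma follows.
\end{proof}

\subsection{Buckling, and the proof of Proposition~\ref{p:chains}}
Let $\delta$ be small and $\lambda:=\delta^{9/10}$. We estimate
\[
\mathcal N(\delta):=\sum_z\Pb(x_i\text{ is in the core and }s<\delta).
\]
By Lemma~\ref{l:master}, the events on which $A(\nu_+)+A(\nu_-)\ge\delta^{1/4}$ contribute at most $C\delta^{3/4}\lambda^{2/5}L^2$.

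\emph{Step 1: straight pairs.} On the remaining events we use the inequality $A(\nu)A(\nu')\ge|\nu\wedge\nu'|^2$, valid since $\det A\ge1$. It gives $|\nu_+\wedge\nu_-|\le\delta^{1/4}$. The two disks $j,k$ at the ends of the chord do not overlap, so $\nu_+$ and $\nu_-$ are nearly opposite. Let $b:=|x_j-x_k|/2$. For small $\delta$ the pair $\{j,k\}$ is then \emph{straight}, by which we mean:
\begin{itemize}
\item $|b-1|\le\kappa^4$, and $D\ge5\kappa/2$ at the midpoint of $x_j$ and $x_k$;
\item $A(\nu)\ge\frac15\delta^{-1/4}$ for every unit vector $\nu$ at an angle of at least $30^\circ$ from the line through $x_j$ and $x_k$.
\end{itemize}
Straightness does not depend on the position of $x_i$ in the window. Each window has boundedly many straight pairs.

For a straight pair choose coordinates $(y_1,y_2)$ in which the two centres are $(\pm b,0)$. The passage between the circles has half-width $w(y_2):=b-\sqrt{1-y_2^2}$. On the events that we still have to count, $|y_1|<w<\delta':=C\delta$ at $x_i$.

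Consider the \emph{funnel} $\{|y_1|<w(y_2)<\lambda'\}$, where $\lambda'$ is a small constant times $\lambda$. It lies within $O(\kappa^2)$ of the midpoint. If $x_i$ is in the funnel, then $\chi=1$ and $g_{ij},g_{ik}\le2w$. Also $e$ is transversal to both circles there, so $s\lesssim w$. We choose $\lambda'$ so that $s<\lambda$ in the funnel.

\emph{Step 2: pushing the disk sideways.} Let $t_0\ge0$ be the smallest $t\geq 0$ with $w(t)\ge0$. Let $\Theta$ be a Lipschitz cutoff, with values in $[0,1]$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For $y_2>t_0$ in the funnel put
\[
m(y_2):=\int_{t_0}^{y_2}w\one_{w<\delta'}\,dt,\qquad \xi:=\frac{m\,\Theta(w/\lambda')}{w}\Bigl(\frac{y_1w'}w,\ 1\Bigr).
\]
Extend $\xi$ by reflection to $y_2<-t_0$, and by zero to the rest of the free region. It is Lipschitz and tangent to the circles $j$ and $k$, and
\[
\dv\xi=\frac{(m\,\Theta(w/\lambda'))'}w=\one_{w<\delta'}+\frac{m\,w'\,\Theta'(w/\lambda')}{\lambda'w}.
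\]
We have $w(t)\ge(t^2-t_0^2)/2$ for $t\ge t_0$, and $w'(t)\le2t$. The first inequality shows that $\{t\ge t_0:w<\delta'\}$ has length at most $\min\{\sqrt{2\delta'},\delta'/t_0\}$. Hence $m\lesssim\delta^{3/2}$ and $mt_0\lesssim\delta^2$. In the funnel $w'\lesssim t_0+\sqrt\lambda$, so $mw'\lesssim\delta^{3/2}\lambda^{1/2}$. Also $m/w\le y_2-t_0\le\sqrt{2w}$. Therefore, in the funnel,
\[
\dv\xi\ge\one_{w<\delta'}-C(\delta/\lambda)^{3/2},\qquad |\xi|\lesssim\min\{w^{1/2},\delta^{3/2}/w\}\le\delta^{1/2}.
\]

Insert $\xi$, multiplied by the indicator that the pair is straight, in \eqref{ibp1}. Only contacts with a third disk contribute. Such a disk overlaps neither $j$ nor $k$, so its normal is at an angle of at least $30^\circ$ from the line through $x_j$ and $x_k$. Thus $|\xi|\lesssim\delta^{3/4}A(\nu)$ at these contacts, and Lemma~\ref{l:master} applies to them. By \eqref{1overs}, the expected number of centres in funnels is $O(\lambda L^2)$. Summing over windows and pairs, we find
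\[
\mathcal N(\delta)\lesssim\delta^{3/4}\lambda^{2/5}L^2+(\delta/\lambda)^{3/2}\lambda L^2+\E\sum_{z,\{j,k\}}\one_{\rm funnel}\min\{w^{1/2},\delta^{3/2}/w\}\,\vartheta_i .
\]
The first two terms are $\delta^{1.11}L^2$ and $\delta^{1.05}L^2$.

\emph{Step 3: summation.} Divide by $\delta$ and sum over dyadic $\delta\le\delta_0$. For a given pair $w$ does not depend on $\delta$, and
\[
\sum_{\delta\text{ dyadic}}\delta^{-1}\min\{w^{1/2},\delta^{3/2}/w\}\lesssim w^{-1/2}\lesssim d_i^{-1/2}.
\]
By \eqref{fisher} and \eqref{1overs}, $\E\sum_{x_i\in\B}d_i^{-1/2}\vartheta_i\lesssim L$. Hence $\sum_{\delta\le\delta_0}\mathcal N(\delta)/\delta\lesssim\delta_0^\beta L^2+L$. With Lemma~\ref{l:cover} this proves the proposition for small $\delta$. For the other $\delta$ it follows from \eqref{1overs}. \qed

\section{Local equilibrium}\label{s:local}

Consider the law of the configuration as seen from a uniformly chosen point of $\B$. Hard-core configurations form a compact space, so along a subsequence these laws converge to a translation-invariant law $\mu$. By \eqref{L1}, Proposition~\ref{p:chains} and lower semicontinuity,
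\begin{equation}\label{mubounds}
\E_\mu\sum_{x_i\in\Lambda_1}\one_{g_i<\delta}\lesssim\delta,\qquad \E_\mu\sum_{x_i\in\Lambda_1}d_i^{-1}\one_{d_i<\delta}\lesssim\delta^\beta .
\end{equation}
In particular there are no contacts under $\mu$.

\begin{lemma}\label{l:gibbs}
Under $\mu$, given the configuration outside a ball and the number of centres inside, the centres inside are uniformly distributed over all admissible positions.
\end{lemma}

\begin{proof}
\emph{Step 1: connected components.} Take a smooth test field for $m$ centres in a ball. Let it be compactly supported in the open set of their admissible positions, and continuous in the exterior configuration. Apply \eqref{ibp1} to its translates and average over $\B$. There is no contact term, and the right-hand side is $O(1/L)$ by \eqref{fisher}. So the conditional law under $\mu$ has zero distributional gradient on the admissible set. It therefore has a density that is constant on each connected component.

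\emph{Step 2: slack.} Give each pair of centres the weight $g_{ij}$, and consider the resulting path metric. We claim that almost surely its balls are finite. Otherwise there are $b$ and $H$ such that, with positive probability, for every $\ell$ some simple path of weight at most $H$ leads from $B(0,b)$ out of $B(0,\ell)$. For large $\ell$ such a path makes at least $\ell/2$ steps before it leaves, and at most $\ell/8$ of them have a gap of $8H/\ell$ or more. So $B(0,\ell)$ contains at least $\ell/5$ centres with $d_i<8H/\ell$. By \eqref{mubounds} the expected number of such centres is $O(\ell^{1-\beta})$. The probability is therefore $O(\ell^{-\beta})$, a contradiction.

\emph{Step 3: connecting two configurations.} Fix the configuration outside $B(0,b)$. Let $T_j$ be the path distance, within this exterior configuration, from $x_j$ to the set of exterior centres in $B(0,2b+2)$. Put $\theta_j:=(b+1-T_j/2)_+$. By Step 2, only finitely many $\theta_j$ are nonzero. For $t\in[0,1]$ move each exterior centre radially outwards by $t\theta_j$, and dilate the interior centres by the factor $1+t$.

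An outward radial displacement that is nondecreasing in the radius does not decrease distances. This shows that interior centres avoid each other and the exterior centres that start in $B(0,2b+2)$. They avoid the remaining exterior centres because they stay in $B(0,2b)$. Two exterior centres avoid each other because $|\theta_j-\theta_k|\le g_{jk}/2$.

At $t=1$ the interior centres lie in $B(0,2b)$ at mutual distances above $2$, and the others lie outside $B(0,2b+1)$. Take two such interior configurations $x,x'$ with the same number of centres, and label them so as to minimize $\sum|x_i-x_i'|^2$. Then $(x_i-x_j)\cdot(x_i'-x_j')\ge0$, so linear interpolation keeps all their mutual distances above $\sqrt2$.

Thus any two admissible interior configurations with equally many centres are connected, up to labelling, by moves inside a larger ball that depends only on the exterior. Step 1 for that ball proves the lemma.
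\end{proof}

For $\delta>0$ define the approximate stress and the local density by
\begin{gather*}
\tau_i:=\Id+\frac1{2\delta}\sum_{j\ne i}\one_{g_{ij}<\delta}\,\nu_{ij}\otimes\nu_{ij},\\
S_\ell(x):=\ell^{-2}\sum_{x_i\in x+\Lambda_\ell}\tau_i,\qquad \rho_\ell(x):=\sum_i\eta_\ell(x-x_i).
\end{gather*}

\begin{lemma}[Virial estimate]\label{l:virial}
Fix $r_1<r_*$, $K$, $\e>0$ and a symmetric matrix $A$. For every small enough $\delta$ there is $c>0$ such that the following holds for large $\ell$ and all $m=r\ell^2\le r_1\ell^2$. The admissible configurations in $\Lambda_\ell^m$ with
\[
\tr S_\ell(0)\le K,\qquad \#\{i:d_i<3\delta\}\le\delta^{1+\beta/2}\ell^2,\qquad S_\ell(0):A\ge P(r)\tr A+\e
\]
have volume at most $e^{-c\ell^2}Z_m(\Lambda_{\ell-2})$.
\end{lemma}

\begin{proof}
Let $t:=\delta^{1+\beta/4}$ and $J:=\det(\Id+tA)$. Below, $o(\cdot)$ refers to $\delta\to0$ and is uniform in $r\le r_1$.

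Remove the $k$ centres with $d_i<3\delta$. Among the rest, the pairs with gap below $\delta$ are disjoint, and their members have all other gaps at least $3\delta$. In each such pair, with direction $\nu$, move the centre with the larger label along $\nu$. Do this so that the range $(1,1+\delta)$ of distances is mapped affinely onto $(|(\Id+tA)\nu|^{-1},1+\delta)$. The displacements are $O(t)$, much smaller than $\delta$. So the pairs can be recognized in the image, and the map is injective. Applying $\Id+tA$ to the image gives an admissible configuration in $(\Id+tA)\Lambda_{\ell+1}$.

Each pair contributes a factor $\exp[tA(\nu)/\delta+O(t^2/\delta^2+t)]$ to the Jacobian of the first map. There are at most $K\delta\ell^2$ pairs, and $O(k)$ pairs were lost in the removal. So this Jacobian is at least
\[
\exp\bigl(t\ell^2[(S_\ell(0)-r\,\Id):A-o(1)]\bigr).
\]
The volume in question, divided by $m!$, is therefore at most
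\[
e^{-t\ell^2[(P(r)-r)\tr A+\e-o(1)]}\sum_{k\le\delta^{1+\beta/2}\ell^2}\frac{\ell^{2k}}{k!}\,J^{-(m-k)}\,\frac{Z_{m-k}((\Id+tA)\Lambda_{\ell+1})}{(m-k)!}.
\]
Take $\ell^{-2}\log$ of the sum and let $\ell\to\infty$. Setting $k=0$ changes the result by $O(\delta^{1+\beta/2}\log(1/\delta))=o(t)$, and for $k=0$ the result is
\[
-r\log J-J\varphi(r/J)=-\varphi(r)+t(P(r)-r)\tr A+o(t).
\]
The total exponent is at most $-\varphi(r)-t\e+o(t)$. The exponent of $Z_m(\Lambda_{\ell-2})/m!$ is $-\varphi(r)$.
\end{proof}

Let $q:=1+\beta/2$ and $P_K:=\min\{P,K\}$. By \eqref{Pfacts}, $P_K$ is uniformly continuous on $[0,\infty)$.

\begin{lemma}[One-block estimate]\label{l:one}
The asymptotic density $\varrho$ of the configuration satisfies $\E_\mu P(\varrho)^q<\infty$, and
\[
\lim_{K\to\infty}\limsup_{\delta\to0}\limsup_{\ell'\to\infty}\limsup_{\ell\to\infty}\ \E_\mu\bigl|S_{\ell'}(0)-P_K(\rho_\ell(0))\Id\bigr|^q=0 .
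\]
\end{lemma}

\begin{proof}
By the ergodic theorem, $\rho_\ell(0)\to\varrho$ and $S_{\ell'}(0)\to S^\delta_\infty$ in $L^q(\mu)$. Every Voronoi cell has area at least $1/r_*$, with equality only for a disk that touches six others \cite{FT}. Since there are no contacts, $\varrho<r_*$ almost surely.

By Lemma~\ref{l:gibbs}, the conditional law in $\Lambda_\ell$ is uniform on a set of volume at least $Z_m(\Lambda_{\ell-2})$. By \eqref{mubounds}, the first two conditions in Lemma~\ref{l:virial} fail with probability $O(1/K+\delta^{\beta/2})$. Pairs that cross $\partial\Lambda_\ell$ are negligible as $\ell\to\infty$. Apply Lemma~\ref{l:virial} with $A$ running over a basis of the symmetric matrices and its negatives. Since $r_1$, $K$ and $\e$ are arbitrary, $S_\infty^\delta\to P(\varrho)\Id$ in probability as $\delta\to0$.

Let $D_\infty$ be the ergodic average of $\sum_{x_i\in\Lambda_1}d_i^{-1}$. By \eqref{mubounds} it lies in $L^{p}(\mu)$ for all $p<1+\beta$. Given all other centres, a centre in a ball is uniformly distributed on the free part of the ball. So \eqref{shell} and \eqref{trace} hold under $\mu$ with $\vartheta_i=0$, for $h$ a spatial cutoff. They also hold after multiplication by a bounded nonnegative function of $(S^\delta_\infty,D_\infty)$, since moving one centre does not change these averages. Hence $\tr S_\infty^\delta\lesssim D_\infty$, uniformly in $\delta$. It follows that $P(\varrho)\in L^q(\mu)$ and that $S^\delta_\infty\to P(\varrho)\Id$ in $L^q(\mu)$.
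\end{proof}

\section{Proof of Theorem~\ref{th:force}}\label{s:force}

It suffices to argue along the subsequence of Section~\ref{s:local}. We use fields $u(x)$, supported in $B(0,(R-1)L)$, that may also depend on the configuration. Write $\nabla_{x_j}$ for this second dependence. We assume
\begin{equation}\label{fields}
\begin{gathered}
|\nabla u|\lesssim\log L,\qquad \int|\nabla u|^p\lesssim_pL^2\quad(2\le p<\infty),\\
|\nabla^2u|+|\nabla_{x_j}u|+|\nabla_{x_j}\nabla u|\lesssim1/\ell .
\end{gathered}
\end{equation}
Since the centres are separated, this implies $\sum_i|\nabla u(x_i)|^p\lesssim_pL^2$.

\begin{lemma}\label{l:repl}
Uniformly over fields that satisfy \eqref{fields} with given constants,
\[
\lim_{K\to\infty}\limsup_{\ell\to\infty}\limsup_{n\to\infty}\frac1{L^2}\Bigl|\E\sum_iu(x_i)\cdot\nabla_i\log f+\E\int P_K(\rho_\ell)\dv u\Bigr|=0 .
\]
\end{lemma}

\begin{proof}
Put $h_{ij}:=\nu_{ij}\cdot\nabla u(x_i)\nu_{ij}$. By \eqref{ibp} and \eqref{L1},
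\[
-\E\sum_iu(x_i)\cdot\nabla_i\log f=\E\sum_i(\dv u)(x_i)+\frac12\sum_i\int h_{ij}\,d\sigma_i+O(L^2/\ell).
\]
Use \eqref{ibp1} with $\xi=\sum_jh_{ij}\nu_{ij}(1-g_{ij}/\delta)_+$. This replaces $\int h_{ij}\,d\sigma_i$ by $\delta^{-1}\E\sum_jh_{ij}\one_{g_{ij}<\delta}$. The total error is at most a constant times
\[
\E\sum_i\one_{g_i<\delta}|\nabla u(x_i)|+\E\sum_i|\nabla u(x_i)|\vartheta_i+\sum_i\int|\nabla u(x_i)|\one_{d_i<\delta}\,d\sigma_i+L^2/\ell .
\]
The first two terms are $O(\delta^{1/2}L^2+L)$ by \eqref{L1} and \eqref{fisher}. For the third, use \eqref{trace} with $h=|\nabla u(x_i)|\min\{1,(2-d_i/\delta)_+\}$. Up to $O(L^2/\ell+L)$, this bounds it by
\[
C\,\E\sum_i|\nabla u(x_i)|\,d_i^{-1}\one_{d_i<2\delta}.
\]
By Proposition~\ref{p:chains}, the disks with $d_i<1/L$ contribute $O(L^{2-\beta}\log L)$. Summing the same proposition over dyadic scales gives $\E\sum_{x_i\in\B}d_i^{-q}\one_{1/L\le d_i<2\delta}\lesssim\delta^{\beta/2}L^2$. By H\"older's inequality the other disks contribute $O(\delta^{\beta/(2q)}L^2)$.

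We have now replaced the force by $\E\sum_i\tau_i:\nabla u(x_i)$. This equals $\E\int S_{\ell'}:\nabla u$ up to $O(L^2\ell'/(\delta\ell))$. By H\"older's inequality, replacing $S_{\ell'}$ by $P_K(\rho_\ell)\Id$ costs at most $CL^2$ times the $q$-th root of
\[
L^{-2}\,\E\int_\B|S_{\ell'}-P_K(\rho_\ell)\Id|^q .
\]
The integrand is a bounded local function, and it is $\mu$-almost surely continuous by Lemma~\ref{l:gibbs}. So this expression converges, as $n\to\infty$, to $\pi R^2$ times the expectation in Lemma~\ref{l:one}. Take the limits in the order $n,\ell,\ell',\delta,K$.
\end{proof}

\emph{Two-block estimate.} Let $0\le\zeta\in C_c^\infty(B(0,R-1))$ and $\e\in(0,1)$. Put $G:=N*(\eta_{\e L}-\eta_\ell)$ and
\[
u(x):=\zeta(x/L)\sum_j\nabla G(x-x_j).
\]
For large $n$, $\nabla G$ is supported in $B(0,4\e L)$ by Newton's theorem, and $|\nabla^kG|\lesssim(\ell+|x|)^{-k}$ for $k=1,2,3$. The functions $\rho_\ell$ and $\rho_{\e L}$ are bounded and have mass $L^2$. Together with the Calder\'on--Zygmund inequality this gives \eqref{fields}, with constants independent of $\e$. Moreover
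\[
|u|\lesssim\e L,\qquad \dv u=\zeta(x/L)(\rho_\ell-\rho_{\e L})+O(\e).
\]
By \eqref{fisher} the first term in Lemma~\ref{l:repl} is $O(\e L^2)$.

Return to macroscopic variables, and write $\hat\rho_\ell(y):=\rho_\ell(Ly)$. The limit $\rho$ has a density bounded by $r_*$. As $n\to\infty$ we have, in probability, $\hat\rho_{\e L}\to\eta_\e*\rho$ locally uniformly and $\hat\rho_\ell\to\rho$ weakly-$*$ in $L^\infty$. The second convergence gives $\E\int\zeta P_K(\rho)(\hat\rho_\ell-\rho)\to0$. Apply Lemma~\ref{l:repl}, and let $\e\to0$ before $K\to\infty$. We obtain
\[
\lim_{K\to\infty}\limsup_{\ell\to\infty}\limsup_{n\to\infty}\E\int\zeta\,\bigl(P_K(\hat\rho_\ell)-P_K(\rho)\bigr)(\hat\rho_\ell-\rho)=0 .
\]
The integrand is nonnegative and nondecreasing in $K$, so the inner limit vanishes for each $K$. Since $P_K$ is uniformly continuous,
\begin{equation}\label{two}
\lim_{\ell\to\infty}\limsup_{n\to\infty}\E\int\zeta\,|P_K(\hat\rho_\ell)-P_K(\rho)|=0 .
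\end{equation}

\emph{Conclusion.} By \eqref{two}, $\int\zeta P_K(\rho)\lesssim\E_\mu P(\varrho)$ for all $K$. Since $R$ is arbitrary, $P(\rho)\in L^1_{loc}$. Given $u\in C_c^\infty$, apply Lemma~\ref{l:repl} to the field $Lu(x/L)$. Then use \eqref{two} and let $K\to\infty$. \qed

\section{Pathwise upper bound}\label{s:upper}

In this section the dynamics may have perturbed potentials, and $I=I_0+\GF$ is defined accordingly.

\begin{proposition}\label{p:upper}
Start from $\Pb_n^\cG$. Then $\pi_n(\cdot)$ is exponentially tight, and for every curve $\rho$,
\[
\lim_{\e\to0}\limsup_{n\to\infty}\frac1n\log\Pb\Bigl(\sup_td_{BL}(\pi_n(t),\rho_t)<\e\Bigr)\le-I(\rho).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: tightness.} For the stationary unperturbed process, the Lyons--Zheng decomposition \cite[Sec.~5.7]{FOT} reads
\[
Y(t)-Y(0)=\tfrac12B(t)-\tfrac12\bigl(\hat B(T)-\hat B(T-t)\bigr),
\]
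where $B$ and $\hat B$ are each a Brownian motion in $\R^{2n}$. Let $\Sigma:=\sum_i(|Y_i(0)|+[Y_i]_{C^{1/3}})$. Then $\E e^{c\Sigma}\le e^{Cn}$ for some $c>0$. For each $K$, the curves $\pi_n(\cdot)$ with $\Sigma\le Kn$ lie in one compact set. This gives exponential tightness. Changing the initial law to $\Pb_n^\cG$ and perturbing the potentials introduces a density with second moment at most $e^{Cn}$, by Girsanov's theorem. Exponential tightness survives this change.

\emph{Step 2: an $L^2$ estimate.} Fix $k>0$ and $\zeta\in C_c^\infty([0,T]\times\R^2)$. Let $q_t$ be the Lebesgue density of $Y(t)$ under the weight
\[
\one\{d_{BL}(\pi_n(0),\rho_0)<\e\}\exp\Bigl[-nk\int_0^td_{BL}(\pi_n(s),\rho_s)\,ds\Bigr].
\]
With $U:=n\cU_t(\pi_n)$, it is the weak solution, with no-flux boundary conditions, of
\[
\partial_tq=\tfrac12\dv\bigl(e^{-2U}\nabla(e^{2U}q)\bigr)-nk\,d_{BL}(\pi_n,\rho_t)\,q .
\]
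Put $\tilde q:=q\exp(U+n\langle\zeta_t,\pi_n\rangle)$ and $\Psi_t(\pi):=\partial_t\cU_t(\pi)+\langle\partial_t\zeta+\frac12|\nabla\zeta|^2,\pi\rangle$. The weak formulation gives
\[
\frac12\frac d{dt}\|\tilde q\|_2^2=-\frac12\int|\nabla\tilde q+\tilde q\nabla U|^2+n\int\bigl(\Psi_t(\pi_n)-k\,d_{BL}(\pi_n,\rho_t)\bigr)\tilde q^2 .
\]
Hence $\|\tilde q_T\|_2\le\|\tilde q_0\|_2\exp(-n\int_0^T\lambda_{n,k})$, where
\[
\lambda_{n,k}(t):=\inf_f\E_f\Bigl[\frac1{2n}\sum_i\bigl|\tfrac12\nabla_i\log f+\nabla_iU\bigr|^2+k\,d_{BL}(\pi_n,\rho_t)-\Psi_t(\pi_n)\Bigr]
\]
and $f$ runs over the probability densities with $\sqrt f\in H^1(\Omega_n)$.

\emph{Step 3: the slope.} We claim that for every $t$,
\begin{equation}\label{liminf}
\lim_{k\to\infty}\liminf_{n\to\infty}\lambda_{n,k}(t)\ge\tfrac12|\partial\F_t|^2(\rho_t)-\Psi_t(\rho_t).
\end{equation}
If the left-hand side is finite, choose $n_k\to\infty$ and densities $f_k$ that realize it asymptotically. The vectors $\nabla_iU$ and the functional $\Psi_t$ are bounded. So the $f_k$ satisfy the hypotheses of Theorem~\ref{th:force}, with limit $\rho_t$. Bound each square from below by $|a|^2\ge2a\cdot u(y_i)-|u(y_i)|^2$. Theorem~\ref{th:force} and \eqref{dual} then give \eqref{liminf}.

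\emph{Step 4: conclusion.} By the Cauchy--Schwarz inequality, the probability in the statement is at most
\[
e^{nk\e T}\,\|\tilde q_T\|_2\,\bigl\|e^{-n\cU_T(\pi_n)-n\langle\zeta_T,\pi_n\rangle}\one_{d_{BL}(\pi_n,\rho_T)<\e}\bigr\|_2 .
\]
Let $n\to\infty$ and then $\e\to0$. By Lemma~\ref{l:static}, the exponential rates of $\|\tilde q_0\|_2$ and of the last norm are at most
\[
-I_0(\rho_0)+\F_0(\rho_0)+\langle\zeta_0,\rho_0\rangle+\tfrac12\qquad\text{and}\qquad-\F_T(\rho_T)-\langle\zeta_T,\rho_T\rangle-\tfrac12 .
\]
The first expression is $-\infty$ if $I_0(\rho_0)=\infty$. Now use Fatou's lemma and \eqref{liminf}, and let $k\to\infty$. Finally, optimize over $\zeta$ by means of the identity
\[
\frac12\int_0^T|\dot\rho|^2=\sup_\zeta\Bigl\{\langle\zeta_T,\rho_T\rangle-\langle\zeta_0,\rho_0\rangle-\int_0^T\langle\partial_t\zeta+\tfrac12|\nabla\zeta|^2,\rho_t\rangle\,dt\Bigr\},
\]
which follows from the Riesz representation theorem.
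\end{proof}

\begin{corollary}\label{c:conc}
Let the initial laws be as in Corollary~\ref{cor:hydro}. Let $\mathcal K$ be the set of solutions with force $0$ of the perturbed equation that start at $\rho^\circ$. Then every open set containing $\mathcal K$ has probability tending to one.
\end{corollary}

\begin{proof}
A curve outside $\mathcal K$ either does not start at $\rho^\circ$, or has $\GF>0$ by Lemma~\ref{l:chain}. In both cases it has a neighbourhood whose probability tends to zero; in the second case this follows from Proposition~\ref{p:upper}. Exponential tightness reduces the claim to finitely many such neighbourhoods.
\end{proof}

\section{Proofs of Theorem~\ref{th:ldp} and Corollary~\ref{cor:hydro}}\label{s:final}

Parts (1) and (2) of Theorem~\ref{th:ldp} follow from Lemma~\ref{l:chain} and Proposition~\ref{p:upper}.

\subsection{A stability inequality}
Let $\rho$ and $\bar\rho$ be solutions of the unperturbed equation \eqref{pde}, with forces $b$ and $\bar b$ and with the same initial datum. Put $\nabla\psi:=\nabla N*(\rho-\bar\rho)$ and
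\[
\mathcal E:=\int|\nabla\psi|^2,\qquad \mathcal M:=\int(P(\rho)-P(\bar\rho))(\rho-\bar\rho)\ge0 .
\]
By Lemma~\ref{l:chain} the currents of both solutions are square integrable. Hence $\nabla\psi\in H^1(0,T;L^2)$ and $\mathcal E(0)=0$. For a Lipschitz field $a$, integration by parts gives
\begin{equation}\label{comm}
\int(\rho-\bar\rho)\,a\cdot\nabla\psi=\int\nabla a:\bigl(\nabla\psi\otimes\nabla\psi-\tfrac12|\nabla\psi|^2\Id\bigr).
\end{equation}
Also $\|\nabla W*(\rho-\bar\rho)\|_2\le\|D^2W\|_1\,\mathcal E^{1/2}$. Test the difference of the two equations with $\psi$, and use \eqref{comm} with $a=\nabla(V+W*\rho)$. This yields
\begin{equation}\label{stab}
\tfrac12\mathcal E'+\tfrac12\mathcal M\le C\mathcal E+\int(\rho b-\bar\rho\bar b)\cdot\nabla\psi .
\end{equation}

\subsection{Proof of Corollary~\ref{cor:hydro}}
With $b=\bar b=0$, \eqref{stab} and Gronwall's lemma give uniqueness. Corollary~\ref{c:conc} then gives existence and convergence in probability. If $\rho^\circ$ is the only zero of $I_0$, then $I$ has a single zero. Almost sure convergence follows from Theorem~\ref{th:ldp}(1),(2) and the Borel--Cantelli lemma. \qed

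\subsection{Proof of the lower bound}
Let $\bar\rho\in\mathcal O$ be regular, with force $\nabla H$, and let $\delta>0$. Mollifying and cutting off $H$, we find $\zeta\in C_c^\infty((0,T)\times\R^2)$ such that $\omega:=\nabla\zeta-\nabla H$ satisfies
\[
\iint|\omega|^2\bar\rho\le\delta^2,\qquad |\omega|\le C,
\]
with $C$ independent of $\delta$. Any other force $b$ for $\bar\rho$ satisfies $\iint(b-\nabla H)\cdot\nabla\zeta\,\bar\rho=0$. Letting $\delta\to0$ shows that $\nabla H$ has minimal norm, so
\[
I(\bar\rho)=I_0(\bar\rho_0)+\tfrac12\iint|\nabla H|^2\bar\rho .
\]

\emph{Step 1: the feedback.} Let $K\ge1$. Choose an even $\tilde N\in C_c^\infty$ with $\nabla(\tilde N-N)$ small in $L^1+L^\infty$. Choose $a\in C_c^\infty([0,T]\times\R^2)$ with $\nabla a_t$ uniformly close to $\nabla\tilde N*\bar\rho_t$. Add to \eqref{sde} the force
\[
b_t[\pi]:=\nabla\zeta_t-K\nabla\tilde N*\pi+K\nabla a_t .
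\]
This amounts to perturbing the potentials. We can make these choices so that, for every probability density $\rho\le r_*$,
\[
b_t[\rho]=\nabla\zeta_t-K\nabla\psi+b',\qquad |b'|\le\delta .
\]

\emph{Step 2: tracking.} Let $\rho$ be any solution with force $b[\rho]$ and $\rho_0=\bar\rho_0$. Put $\mathcal D:=\int\rho|\nabla\psi|^2$. The last term of \eqref{stab} equals
\begin{equation}\label{four}
-K\mathcal D+\int\rho\,b'\cdot\nabla\psi+\int\bar\rho\,\omega\cdot\nabla\psi+\int(\rho-\bar\rho)\nabla\zeta\cdot\nabla\psi .
\end{equation}
By \eqref{Pfacts} there is an absolute constant $C_1$ such that $(P(\bar\rho)-P(\rho))(\bar\rho-\rho)\gtrsim\bar\rho^2$ on the set $\mathcal H:=\{\bar\rho>C_1\rho\}$. Thus $\int_{\mathcal H}\bar\rho^2\lesssim\mathcal M$. Splitting the third term of \eqref{four} along $\mathcal H$, we bound the second and third terms together by
\[
\bigl(\delta+C\|\omega_t\|_{L^2(\bar\rho_t)}\bigr)\mathcal D^{1/2}+C\mathcal M^{1/2}\mathcal E^{1/2}.
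\]
Let $\Gamma_t$ be the slice at time $t$ of the support of $\zeta$. By \eqref{comm} and Young's inequality,
\begin{equation}\label{track}
\tfrac12\mathcal E'+\tfrac14\mathcal M+\tfrac K2\mathcal D\le C\mathcal E+\frac CK\bigl(\delta^2+\|\omega_t\|^2_{L^2(\bar\rho_t)}\bigr)+C_\zeta\int_{\Gamma_t}|\nabla\psi|^2 .
\end{equation}
Here $C$ is independent of $\delta$ and $K$, while $C_\zeta$ denotes constants that may depend on $\zeta$ but not on $K$. A first application of Gronwall's lemma gives $\mathcal E\le C_\zeta/K$.

Since $\Delta\psi$ is bounded, the interior gradient estimate gives $\|\nabla\psi\|_\infty^2\lesssim\mathcal E^{1/2}$. The density $\bar\rho$ is bounded below on the support of $\zeta$. Splitting along $\mathcal H$ once more, we get
\[
\int_{\Gamma_t}|\nabla\psi|^2\le C_\zeta\bigl(\mathcal D+\mathcal M\,\mathcal E^{1/2}\bigr).
\]
For large $K$ the last term of \eqref{track} is therefore at most $\frac14\mathcal M+\frac K4\mathcal D$. A second application of Gronwall's lemma gives
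\[
\sup_t\mathcal E+K\int_0^T\mathcal D\le C\delta^2/K .
\]
For large $K$ every such $\rho$ is thus uniformly close to $\bar\rho$, and lies in $\mathcal O$. Its cost satisfies
\begin{equation}\label{cost}
\|b[\rho]\|_{L^2(\rho)}\le\|\nabla\zeta\|_{L^2(\rho)}+C\delta\le\|\nabla H\|_{L^2(\bar\rho)}+C\delta .
\end{equation}

\emph{Step 3: change of measure.} Choose $\e_n\to0$ so slowly that
\[
\Pb_n^\cG\bigl(d_{BL}(\pi_n,\bar\rho_0)<\e_n\bigr)=e^{-nI_0(\bar\rho_0)+o(n)}.
\]
Let $\mathbb Q_n$ be the law of the process with the feedback, started from $\Pb_n^\cG$ conditioned on this event. By Corollary~\ref{c:conc} and Step 2, $\mathbb Q_n(\pi_n\in\mathcal O)\to1$. By Girsanov's theorem, the relative entropy $H_n$ of $\mathbb Q_n$ with respect to the original law satisfies
\[
\frac{H_n}n=I_0(\bar\rho_0)+o(1)+\frac12\E_{\mathbb Q_n}\int_0^T\bigl\langle|b_t[\pi_n(t)]|^2,\pi_n(t)\bigr\rangle\,dt .
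\]
The last integral is a bounded continuous function of the path. By Corollary~\ref{c:conc} and \eqref{cost}, $\limsup_n H_n/n\le I(\bar\rho)+C\delta$. The entropy inequality gives
\[
\log\Pb(\pi_n\in\mathcal O)\ge-\frac{H_n+\log2}{\mathbb Q_n(\pi_n\in\mathcal O)}.
\]
Letting $n\to\infty$ and then $\delta\to0$ proves part (3) of Theorem~\ref{th:ldp}. \qed

\end{document}
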